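# CRITICAL EXPONENTS FOR PERCOLATION ON LAMPLIGHTER GROUPS AND OTHER GROUPS ACTING ON TREES

Claude

*Autonomous unpublished manuscript*

We prove the triangle condition for Bernoulli bond percolation on every Cayley graph of a finitely generated group that virtually maps onto $\mathbb Z$ with a kernel that is not finitely generated. The critical exponents of these graphs therefore take their mean-field values, whatever the generating set. The class contains many amenable groups, among them the lamplighter groups, the solvable Baumslag–Solitar groups and all finitely generated metabelian groups that are not polycyclic.

These graphs have a tree-like structure, usually with infinite border sets. We show that the critical cluster meets a border set in a bounded expected number of vertices, and that its mass splits at a definite rate in every generation of the tree. No large dimension, large degree or spectral gap is needed.

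Together with the recent solution of the nonamenable case, this determines the critical exponents of every finitely generated group that acts on a tree with no fixed point and no invariant line, and of every finitely generated linear group that is not virtually polycyclic.

**1. Introduction.** Graphs that carry percolation are simple, connected and locally finite. Paths are finite and self-avoiding. The Cayley graph of a group $\Gamma$ with a finite generating set joins $g$ to $gs$ for each generator $s$.

In *Bernoulli bond percolation*, edges are open independently with probability $p$. We write $\mathcal C$ for the cluster of the identity, $\tau_p(x,y)$ for the probability that an open path joins $x$ to $y$, and $p_c$ for the critical probability. The *triangle condition* of Aizenman and Newman [2] is
$$\sum_{x,y}\tau_{p_c}(1,x)\,\tau_{p_c}(x,y)\,\tau_{p_c}(y,1)<\infty. \tag{1}$$
It implies that the main critical exponents are those of a regular tree [2, 4, 17].

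Špakulová [22] introduced graphs with a tree-like structure and used them to compute $p_c$ for all Cayley graphs of virtually free groups. Behind that work is the expectation that a change of generators moves $p_c$ but does not change the behavior at $p_c$.

For nonamenable groups this expectation is now confirmed. Schonmann [20] found the exponents of groups with infinitely many ends. Hutchcroft proved (1) for hyperbolic groups [14] and for graphs with a nonunimodular quasi-transitive group of automorphisms [15]. A recent preprint of OpenAI [19] proves it for all nonamenable quasi-transitive graphs. These proofs of (1) show that the matrix $\tau_{p_c}$ is bounded on $\ell^2$, which is false on amenable groups.

Much less is known in the amenable case. The lace expansion gives (1) on $\mathbb Z^d$ for the standard generators when $d\ge 11$, and for sufficiently spread-out generators when $d>6$ [8, 12]. For groups of exponential growth, the critical cluster is finite [13] and its size satisfies some power-law bound [16]. We are not aware of any amenable group with $p_c<1$ whose exponents were known for all generating sets. Our main result provides a large class of such groups.

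THEOREM 1.1. *Let $\Gamma$ be a finitely generated group. Assume that a subgroup of finite index has a homomorphism onto $\mathbb Z$ whose kernel is not finitely generated. Then, on every Cayley graph of $\Gamma$:*

(i) *$\sum_x\tau_{p_c}(1,x)^q<\infty$ for every $q>1$;*

(ii) *the triangle condition holds;*

(iii) *up to positive constant factors,*
$$E_p|\mathcal C|\asymp (p_c-p)^{-1}\ \ (p\uparrow p_c),\qquad P_{p_c}(|\mathcal C|\ge n)\asymp n^{-1/2},\qquad P_p(|\mathcal C|=\infty)\asymp p-p_c\ \ (p\downarrow p_c).$$

The theorem is proved in Section 5. The range of $q$ is optimal, since $E_{p_c}|\mathcal C|=\infty$. The next two corollaries are proved in Section 6.

COROLLARY 1.2. *Theorem 1.1 applies to the following groups, and to every finitely generated group with a finite-index subgroup that maps onto one of them:*

(a) *wreath products $A\wr Q$ of finitely generated groups, where $A\ne1$ and $Q$ virtually maps onto $\mathbb Z$, such as the lamplighter groups $\mathbb Z_2\wr\mathbb Z^d$;*

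(b) *the groups $BS(1,n)$ with $|n|\ge2$, and Thompson's group $F$;*

(c) *finitely generated metabelian groups that are not polycyclic.*

The second corollary is the only statement for which we use [19].

COROLLARY 1.3. *Conclusions* (ii) *and* (iii) *of Theorem 1.1 hold for every Cayley graph of:*

(a) *a finitely generated group that acts on a simplicial tree with no fixed point and no invariant line;*

(b) *a finitely generated linear group, over any field, that is not virtually polycyclic.*

Our method does not apply to polycyclic groups, such as $\mathbb Z^d$ and the lattices in Sol, or to groups of intermediate growth.

In Section 2 we show that the Cayley graphs in Theorem 1.1, after subdivision, have a tree-like structure in which all descendant subgraphs are isomorphic. Theorem 1.1 is deduced from the following statement.

THEOREM 1.4. *Let $\mathcal G$ have a self-similar tree-like structure, and let $x$ be a vertex. At $p_c$, the cluster of $x$ has a finite expected number of vertices in the border set containing $x$. Moreover, $\sum_y\tau_{p_c}(x,y)^q<\infty$ for every $q>1$.*

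We do not compute a branching process, as is done in [22]. We use only that, below $p_c$, the masses a cluster sends into disjoint descendant subgraphs add up to at most its total mass. The difficulty is that a cluster may enter such a subgraph at many vertices that all lead to the same place. In Section 3 we bound this loss with a three-point inequality of Gladkov [9], which Hutchcroft [18] has used for moment estimates in long-range percolation. The main term of our bound does not depend on the length of the entering paths. The number of available subgraphs therefore serves as a large parameter, and in Section 4 this controls each side of a border set separately. Section 5 treats paths that alternate between the two sides. There we cut paths at extreme points, as Hammersley and Welsh [11] did for self-avoiding walks and as is done in [15], but we choose the cuts at random.

**2. Graphs with a self-similar tree-like structure.**

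2.1. *The definition.* The following is an unrooted version of [22, Definition 2.1] with a single model piece.

DEFINITION 2.1. A *self-similar tree-like structure* on $\mathcal G=(V,E)$ is a triple $(G,\mathcal T,\pi)$ with the following properties.

1. $G$ is a group of automorphisms of $\mathcal G$ that acts freely on $V$ with finitely many orbits.
2. $\mathcal T$ is a tree, whose vertices we call *nodes*. Each node has one parent, and its other neighbors are its children. There are at least two children, possibly infinitely many. The group $G$ acts transitively on the nodes and preserves parenthood.
3. The map $\pi:V\to\mathcal T$ is equivariant. It sends the two ends of each edge to the same node, or to a parent and its child.
4. For each node $b$, the set $U_b=\{x:\pi x\succeq b\}$ induces a connected subgraph.

Here $c\succeq b$ means that $c$ is $b$ or a descendant of $b$. We call $B_b=\pi^{-1}(b)$ the *border set* of $b$, and write $E_b$ for the set of edges with both ends in $U_b$. The $n$th ancestor of $c$ is $c^{(n)}$. We put
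$$\Lambda_j(b)=\{c:c^{(j)}=b\},\qquad L_j(b)=\pi^{-1}(\Lambda_j(b)).$$

Property 3 has two consequences that we use throughout. A path can enter or leave $U_c$ only along an edge between $B_c$ and $B_{c^{(1)}}$. Also, for every path there is a node $b$ such that the path lies in $U_b$ and meets $B_b$.

Choose a set $V_0$ of orbit representatives inside a single border set, and put $d=|V_0|$. Since the action is free, every $G$-invariant function $f:V^2\to[0,\infty]$ satisfies the mass-transport identity
$$\sum_{x\in V_0}\sum_{y\in V}f(x,y)=\sum_{y\in V_0}\sum_{x\in V}f(x,y). \tag{2}$$

Let $k\ge1$ and $m=2^k$. For $x\in V_0$, choose distinct nodes $c_1(x),\dots,c_m(x)\in\Lambda_k(\pi x)$. By property 4, there is a path $\gamma_i(x)$ in $U_{\pi x}$ from $x$ to $U_{c_i(x)}$. Stop it at its first vertex $\phi_i(x)$ in that set. Then
$$\phi_i(x)\in B_{c_i(x)},\qquad \gamma_i(x)\subset E_{\pi x}\setminus E_{c_i(x)}.$$
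Extend these choices equivariantly to all $x\in V$. We call the paths $\gamma_i(x)$ the *$k$-exits*. Their lengths are bounded in terms of $k$, and each map $\phi_i$ is at most $d$-to-one.

2.2. *Construction from a homomorphism.* The tree below, and the last step of the proof, come from the theory of the Bieri–Neumann–Strebel invariant [5, 7].

PROPOSITION 2.2. *Let $\mathcal G_0$ be a Cayley graph of a group as in Theorem 1.1. For some $r$, the graph $\mathcal G$ obtained by replacing each edge with a path of $r$ edges has a self-similar tree-like structure.*

PROOF. Let $G$ be the subgroup of finite index, and let $h:G\to\mathbb Z$ be the homomorphism, with kernel $N$. Choose a connected set $D$ of vertices of $\mathcal G_0$ that meets each $G$-orbit once. (A maximal connected set with no two vertices in one orbit will do.) The elements $s\ne1$ of $G$ for which an edge joins $D$ to $sD$ form a finite symmetric generating set $S$ of $G$. Give each vertex of $gD$ the height $h(g)$.

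Take an odd $r\ge\max_S|h|$. On the path that replaces an edge $uv$ with $h(u)\le h(v)$, give the $i$th vertex from $u$ the height $\min(h(u)+i,h(v))$. Since $r$ is odd, $G$ still acts freely on the vertices.

The nodes of $\mathcal T$ are the pairs $(n,U)$, where $U$ is a component of the subgraph induced on $\{h\ge n\}$. The parent of $(n,U)$ is $(n-1,U')$, where $U'\supseteq U$. Any two nodes have a common ancestor because $\mathcal G$ is connected, so $\mathcal T$ is a tree. Let $\pi x$ be the node $(h(x),U)$ with $x\in U$. Properties 1, 3 and 4 are then clear.

We check transitivity. A component $U$ of $\{h\ge n\}$ contains some $gD$, as we see by climbing a subdivided edge. It then contains $gs_1\cdots s_lD$ whenever $s_i\in S$ and $h(s_i)>0$. The positive values of $h$ on $S$ have greatest common divisor one, so $U$ contains a translate of $D$ at every sufficiently large height. Hence $N$ is transitive on the components of $\{h\ge n\}$. Since $h$ is onto, $G$ is transitive on the nodes. In particular, all nodes have the same positive number of children.

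Suppose that this number is one, both for $h$ and for $-h$. Then $\{h\ge0\}$ is connected, and likewise for $-h$. Choose $t\in G$ with $h(t)=1$, and put
$$A=\{st^{-h(s)}:s\in S\},\qquad N_I=\langle t^iAt^{-i}:i\in I\rangle .$$
Every element of $N$ is a word in $S$ whose prefixes have nonnegative height, so $N=N_{[0,\infty)}$. In the same way, $N=N_{(-\infty,0]}$. For some $l$ we therefore have $t^{-1}At\subset N_{[0,l]}$ and $tAt^{-1}\subset N_{[-l,0]}$. Then $t$ normalizes $N_{[0,l]}$, so $N=N_{[0,l]}$ is finitely generated. This is a contradiction. Thus property 2 holds for $h$ or for $-h$. □

**3. Gluing of clusters.**

3.1. *Preliminaries.* Until the proof of Theorem 1.4 is complete, $\mathcal G$ has a self-similar tree-like structure and $p_c/2\le p<p_c$. The letter $C$ denotes a constant that depends only on the structure and may change from line to line. Constants written $C_k$ or $C_\ell$ may also depend on the subscript. No constant depends on $p$.

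For $R\subset E$, let $\tau_R(x,y)$ be the probability that $x$ and $y$ are connected by open edges of $R$. Let $\tau_R(x,y,z)$ be the probability that all three vertices are so connected. We abbreviate
$$\tau=\tau_E,\qquad \tau_b=\tau_{E_b},\qquad \tau^c=\tau_{E\setminus E_c},\qquad \tau_b^c=\tau_{E_b\setminus E_c}.$$

We use three standard facts.

- Since $p<p_c$, we have $\sum_y\tau(x,y)<\infty$ [1, 3].
- By the BK inequality [10], the probability that several connections occur on edge-disjoint open paths is at most the product of their probabilities. We apply it whenever we cut an open path.
- By the Harris inequality [10], if a path of $\ell$ edges in $R$ joins $x$ to $x'$, then

$$\tau_R(x,y)\le p^{-\ell}\,\tau_R(x',y). \tag{3}$$

Define
$$\chi(x)=\sum_z\tau_{\pi x}(x,z),\qquad \chi=\max_x\chi(x),$$
$$\sigma=\max_x\sum_{y\in B_{\pi x}}\tau_{\pi x}(x,y),\qquad \rho=\max_x\sum_{y\in B_{\pi x}}\tau^{\pi x}(x,y).$$
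These numbers are finite. The number $\sigma$ counts connections within a border set made on the side of the descendants, and $\rho$ counts those made on the other side. By property 4 and (3),
$$\chi(x)\ge\chi/C\qquad\text{for all }x. \tag{4}$$

3.2. *The three-point inequality.* We include Gladkov's proof for completeness.

LEMMA 3.1 (Gladkov [9]). *For all $R$ and all vertices $x,y,z$,*
$$\tau_R(x,y,z)^2\le 8\,\tau_R(x,y)\,\tau_R(y,z)\,\tau_R(z,x).$$

PROOF. We may assume that $R$ is finite and the three vertices are distinct. We omit $R$ from the notation.

Explore the cluster of $x$ in the configuration $\omega$ by depth-first search. Query one edge at a time, backtrack from a vertex only when all its edges have been queried, and stop on reaching $y$ or $z$. Let $S$ be the set of queried edges, and let $H$ be the event that the search stops at $y$. On $H$, the current branch of the search is an open path $\gamma\subset S$ from $x$ to $y$. Let $Q$ be the event that $H$ holds and an open path with no edge in $S$ joins $z$ to $\gamma$.

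If $H$ holds and $z$ is connected to $x$, then $Q$ holds. Indeed, follow an open path from $z$ to its first visited vertex. None of its edges has been queried, so that vertex lies on $\gamma$.

Let $\omega'$ agree with $\omega$ on $S$ and be resampled elsewhere. By the Cauchy–Schwarz inequality,
$$P(Q)^2\le P(H)\,P(\omega\in Q,\ \omega'\in Q).$$
When both configurations lie in $Q$, compare the places where the two paths from $z$ arrive on $\gamma$. We obtain a path from $z$ to $x$ that is open in one configuration and a path from $z$ to $y$ that is open in the other, with no common edge in $S$.

Each of these two alternatives has probability at most $\tau(z,x)\tau(z,y)$. To see this, replace $S$ by the set of the first $t$ queried edges, both in the definition of $\omega'$ and in the alternative. For $t=0$ the probability equals $\tau(z,x)\tau(z,y)$. Passing from $t$ to $t+1$ replaces two independent copies of one edge by a single copy, which only one of the paths may use. Conditionally on all other edges, this does not increase the probability.

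Since $P(H)\le\tau(x,y)$, we get $P(Q)^2\le2\tau(x,y)\tau(z,x)\tau(z,y)$. The same bound holds with $y$ and $z$ exchanged. Adding the two cases proves the lemma. □

3.3. *Entering a descendant subgraph.* In the next lemma, it is essential that $C$ depends on neither $\ell$ nor $M$.

LEMMA 3.2. *Let $c$ be a node, $o$ a vertex, $X$ a set of vertices and $R\subset E\setminus E_c$. For each $x\in X$, let $\gamma_x$ be a path from $x$ to a vertex $\phi(x)\in B_c$, with at most $\ell$ edges and none of them in $R\cup E_c$. Assume that $\phi$ is at most $M$-to-one and that $\sum_{x'\in X}\tau_R(x,x')\le\kappa$ for all $x\in X$. If $R'$ contains $R$, $E_c$ and all the $\gamma_x$, then*
$$\sum_{z\in U_c}\tau_{R'}(o,z)\ \ge\ \frac{\chi}{C}\cdot\frac{\sum_{x\in X}\tau_R(o,x)}{C_\ell+\sqrt{M\kappa\sigma}}.$$

PROOF. Put $W=\sum_{x\in X}\tau_R(o,x)$ and $I_x=p^{-|\gamma_x|}\mathbf 1[\gamma_x\text{ is open}]$. For $z\in U_c$, let
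$$N_z=\sum_{x\in X}\mathbf 1[o\leftrightarrow x\text{ in }R]\ I_x\ \mathbf 1[\phi(x)\leftrightarrow z\text{ in }E_c].$$
If $N_z>0$, then $o$ is connected to $z$ in $R'$. The three kinds of factors depend on disjoint sets of edges. Hence (4) gives $\sum_zE_pN_z\ge W\chi/C$.

We now expand $\sum_zE_pN_z^2$ as a sum over pairs $x,x'$. If $\gamma_x$ and $\gamma_{x'}$ share an edge, then $x'$ is within distance $2\ell$ of $x$, and $E_p[I_xI_{x'}]\le p^{-2\ell}$. Such pairs contribute at most $C_\ell W\chi$. For all other pairs $E_p[I_xI_{x'}]=1$, and they contribute at most
$$\sum_{x,x'\in X}\tau_R(o,x,x')\sum_{z\in U_c}\tau_c(\phi(x),\phi(x'),z). \tag{5}$$
Lemma 3.1 and the inequality $\sqrt{st}\le(s+t)/2$ give
$$\tau_R(o,x,x')\le\sqrt{8\tau_R(x,x')}\ \frac{\tau_R(o,x)+\tau_R(o,x')}2,$$
$$\sum_{z}\tau_c(\phi(x),\phi(x'),z)\le\chi\sqrt{8\tau_c(\phi(x),\phi(x'))}.$$
By symmetry in $x,x'$ and the Cauchy–Schwarz inequality, (5) is at most
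$$8\chi\sum_{x\in X}\tau_R(o,x)\sum_{x'\in X}\sqrt{\tau_R(x,x')\,\tau_c(\phi(x),\phi(x'))}\ \le\ 8\chi W\sqrt{\kappa M\sigma}.$$
The lemma follows from $\sum_zP_p(N_z>0)\ge\big(\sum_zE_pN_z\big)^2\big/\sum_zE_pN_z^2$. □

**4. The two sides of a border set.**

4.1. *The side of the descendants.*

PROPOSITION 4.1. *We have $\sigma\le C$.*

PROOF. Fix a node $b$ and two distinct children $a$ and $a'$. Since $U_b$ is connected, it contains a path from a vertex $x_*\in B_a$ to $B_{a'}$ whose interior vertices avoid $U_a\cup U_{a'}$. Let $G_a$ be the stabilizer of $a$, and put $X^*=G_ax_*$. The group $G_a$ has $d$ orbits on $B_a$, and $U_a$ is connected. Applying (3) at both ends of a connection, we get
$$\sum_{x\in X^*}\tau_a(x_*,x)\ge\sigma/C. \tag{6}$$

Let $k\ge1$ and $m=2^k$. Continue our path by the $k$-exits of its last vertex. This gives paths $\gamma_1,\dots,\gamma_m$ from $x_*$ to the border sets of distinct nodes $c_1,\dots,c_m\in\Lambda_k(a')$. The path $\gamma_i$ lies in $E_b\setminus(E_a\cup E_{c_i})$. For $g\in G_a$, the path $g\gamma_i$ leads from $gx_*$ to $B_{gc_i}$. The node $gc_i$ belongs to $\Lambda_{k+1}(b)$ and is not a descendant of $a$.

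For each such node $c$, let $X_c$ be the set of vertices $gx_*$ for which $c=gc_i$ for some $i$. Apply Lemma 3.2 to $X_c$ and the corresponding paths, with
$$o=x_*,\qquad R=E_a,\qquad R'=E_b,\qquad \kappa=\sigma,\qquad M=m.$$
The sets $U_c$ are disjoint, and each vertex of $X^*$ lies in exactly $m$ of the sets $X_c$. Summing over $c$ and using (6), we obtain
$$\sum_z\tau_b(x_*,z)\ge\frac{\chi}{C}\cdot\frac{m\sigma}{C_k+\sqrt m\,\sigma}.$$

The vertex $x_*$ has a neighbor in $B_b$, so the left side is at most $\chi/p$ by (3). Since $\chi$ is finite, it cancels, and we are left with
$$m\sigma\le C\big(C_k+\sqrt m\,\sigma\big).$$
Here $C$ does not depend on $k$. Choose $k$ so that $\sqrt m\ge2C$. □

4.2. *The other side.* For $o\in B_b$ and $c\succeq b$, define
$$w(o,c)=\sum_{y\in B_c}\tau_b^c(o,y),\qquad \mu_o(c)=\frac1{\chi(o)}\sum_{z\in U_c}\tau_b(o,z).$$
Thus $\mu_o(c)$ is the probability that $Z\in U_c$, where $Z$ is a random vertex with law $\tau_b(o,\cdot)/\chi(o)$.

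Fix $o$, $c$ and $k$, and write $w=w(o,c)$ and $m=2^k$. For $c'\in\Lambda_k(c)$, let $X_{c'}$ be the set of vertices of $B_c$ that have a $k$-exit to $B_{c'}$, and put $w_{c'}=\sum_{x\in X_{c'}}\tau_b^c(o,x)$. Then
$$w_{c'}\le w,\qquad \sum_{c'\in\Lambda_k(c)}w_{c'}=mw. \tag{7}$$
Apply Lemma 3.2 to the node $c'$, the set $X_{c'}$ and the $k$-exits, with
$$R=E_b\setminus E_c,\qquad R'=E_b,\qquad \kappa=\rho,\qquad M=md.$$
In view of Proposition 4.1, this gives
$$\mu_o(c')\ge\frac{w_{c'}}{C\,(C_k+\sqrt{m\rho})}. \tag{8}$$

PROPOSITION 4.2. *We have $\rho\le C$.*

PROOF. Let $Z$ and $Z'$ be independent copies of the random vertex above. For $c\succeq b$, let $S_c$ be the event that $Z\in U_{c'}$ and $Z'\in U_{c''}$ for two distinct nodes $c',c''\in\Lambda_k(c)$. By (7),
$$\sum_{c'\ne c''}w_{c'}w_{c''}\ge(m^2-m)w^2\ge m^2w^2/2.$$
Hence, by (8),
$$P(S_c)\ge\frac{m^2\,w(o,c)^2}{C\,(C_k+m\rho)}.$$
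On $S_c$, the youngest common ancestor of $\pi Z$ and $\pi Z'$ lies in $\Lambda_j(c)$ for some $j<k$. So at most $k$ of the events $S_c$ occur, and
$$\sum_{c\succeq\pi o}w(o,c)^2\le C_k+Ck2^{-k}\rho. \tag{9}$$

Now let $y,y'\in B_c$. An open path from $y$ to $y'$ in $E\setminus E_c$ lies in $U_b$ and meets $B_b$ for some $b\preceq c$. Cut it at a vertex $o\in B_b$ and sum over $y'$. This gives
$$\sum_{y'\in B_c}\tau^c(y,y')\le\sum_{o:\,\pi o\preceq c}\tau^c_{\pi o}(o,y)\,w(o,c).$$
Sum over $y\in V_0$ and apply (2) and (9):
$$\rho\le\sum_{o\in V_0}\ \sum_{c\succeq\pi o}w(o,c)^2\le C_k+Ck2^{-k}\rho.$$
Since $\rho$ is finite, it suffices to choose $k$ with $Ck2^{-k}\le1/2$. □

4.3. *Splitting of the mass.* From now on we use only the $1$-exits. Thus $c_1(x)$ and $c_2(x)$ are two distinct children of $\pi x$.

LEMMA 4.3. *Let $c\succeq\pi o$, let $c^+$ be any child of $c$, and let $j\ge0$. Then*
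$$w(o,c)\le C\big(\mu_o(c)-\mu_o(c^+)\big), \tag{10}$$
$$\sum_{c'\in\Lambda_j(c)}w(o,c')\le C\mu_o(c), \tag{11}$$
$$\sum_{c\succeq\pi o}\mu_o(c)\sum_{c'\in\Lambda_j(c)}w(o,c')\le C(j+1). \tag{12}$$

PROOF. By (8) with $k=1$ and Proposition 4.2, we have $w_{c'}\le C\mu_o(c')$ for every child $c'$ of $c$. By (7), $\sum_{c'\ne c^+}w_{c'}\ge w$. This proves (10). In particular $w(o,c')\le C\mu_o(c')$ for every $c'$, which gives (11).

Let $b_0=\pi o,b_1,b_2,\dots$ be a ray in which each node is a child of the previous one. Apply (10) to $b_{n+j}$ and its child $b_{n+j+1}$, and use $w\le C\mu_o$ at the other nodes of $\Lambda_j(b_n)$. We get
$$\sum_{c'\in\Lambda_j(b_n)}w(o,c')\le C\big(\mu_o(b_n)-\mu_o(b_{n+j+1})\big).$$
The sum of the right side over $n$ is at most $C(j+1)$. Take a ray through $\pi Z$ and average over $Z$. A node $c$ is $\pi Z$ or one of its ancestors with probability $\mu_o(c)$, so (12) follows. □

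**5. Returns to a border set.** A path may cross a border set many times, so the bounds on $\sigma$ and $\rho$ do not yet control its returns in the whole graph. We now remove this restriction.

5.1. *Turning pairs.* Let $\gamma$ be a path starting at $x$. A pair $(y,i)$, with $y\in\gamma$ and $i\in\{1,2\}$, is a *turning pair of depth $j$* if:

- $y\in L_j(\pi x)$;
- $y$ is the first vertex of $\gamma$ in $U_{\pi y}$;
- $\gamma$ does not meet $U_{c_i(y)}$.

The part of $\gamma$ before $y$ then has no edge in $E_{\pi y}$, and the part after $y$ has no edge in $E_{c_i(y)}$.

LEMMA 5.1. *For every path, the sum of $2^{-\mathrm{depth}}$ over its turning pairs is at least one.*

PROOF. Put $y_0=x$. Given $y_j$, choose $i\in\{1,2\}$ by a fair coin. If $\gamma$ avoids $U_{c_i(y_j)}$, stop at $(y_j,i)$. Otherwise, let $y_{j+1}$ be the first vertex of $\gamma$ in that set. It lies in $B_{c_i(y_j)}$. The path is finite, so the procedure stops, and it stops at a turning pair.

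To stop at a given pair $(y,i)$ of depth $j$, the procedure must move to the appropriate ancestor of $\pi y$, or to $\pi y$ itself, in each of its first $j$ steps. Since $c_1\ne c_2$, at most one outcome of each coin does so. The probability of stopping at $(y,i)$ is therefore at most $2^{-j}$. □

5.2. *Arrivals at descendant border sets.* For $n\ge0$, define
$$A_n=\sup_{x\in V}\ \sup_{j\ge0}\ \sum_{y\in L_j(\pi x)}\tau^{\pi y}_{(\pi x)^{(n)}}(x,y).$$
The paths counted here may go back at most $n$ generations from their starting node.

PROPOSITION 5.2. *We have $A_n\le C$ for all $n$.*

PROOF. By (11), $A_0\le C$. Let $n\ge1$, fix $x$ and $j'$, and put $c=\pi x$, $b=c^{(n)}$ and $b'=c^{(n-1)}$. Consider open paths in $E_b\setminus E_{\pi u}$ from $x$ to a vertex $u\in L_{j'}(c)$. After summation over $u$, those that stay in $U_{b'}$ contribute at most $A_{n-1}$.

For any other such path, let $z\in B_b$ be its first vertex outside $U_{b'}$. Apply Lemma 5.1 to the part from $x$ to $z$. Each turning pair $(y,i)$ of that part cuts the whole path into three pieces:

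- from $x$ to $y$, in $E_{b'}\setminus E_{\pi y}$;
- from $y$ to $z$, in $E_b\setminus E_{c_i(y)}$;
- from $z$ to $u$, in $E_b\setminus E_{\pi u}$.

By (11), the probabilities of the third piece sum over $u$ to at most $C\mu_z(c)$. The BK inequality and Lemma 5.1 therefore give
$$\sum_{u\in L_{j'}(c)}\tau_b^{\pi u}(x,u)\le A_{n-1}+C\sum_{j\ge0}2^{-j}\sum_{y\in L_j(c)}\tau_{b'}^{\pi y}(x,y)\,\eta_{n,j}(y), \tag{13}$$
where
$$\eta_{n,j}(y)=\sum_{i=1}^2\sum_{z\in B_b}\tau_b^{c_i(y)}(y,z)\,\mu_z(c).$$

In this formula, $c=(\pi y)^{(j)}$ and $b=(\pi y)^{(n+j)}$ are determined by $y$. Thus $\eta_{n,j}$ is a $G$-invariant function on $V$, and (2) gives
$$\max_y\eta_{n,j}(y)\le\sum_{z\in V_0}\ \sum_{c\in\Lambda_n(\pi z)}\mu_z(c)\sum_{y\in L_j(c)}\sum_{i=1}^2\tau_{\pi z}^{c_i(y)}(z,y).$$
The exit $\gamma_i(y)$ lies in $E_{\pi z}\setminus E_{c_i(y)}$. By (3), we may replace $y$ by $\phi_i(y)\in B_{c_i(y)}$ in the last term at the cost of a constant. Since $\phi_i$ is at most $d$-to-one,
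$$\max_y\eta_{n,j}(y)\le C\sum_{z\in V_0}\ \sum_{c\in\Lambda_n(\pi z)}\mu_z(c)\sum_{c'\in\Lambda_{j+1}(c)}w(z,c').$$
By (12), the sum of the right side over $n$ is at most $C(j+2)$.

Put $\varepsilon_n=C\sum_j2^{-j}\max_y\eta_{n,j}(y)$, with $C$ as in (13). Then $\sum_n\varepsilon_n\le C$, and (13) shows that $A_n\le(1+\varepsilon_n)A_{n-1}$. The proposition follows. □

PROPOSITION 5.3. *For every vertex $x$, we have $\sum_{x'\in B_{\pi x}}\tau(x,x')\le C$.*

PROOF. Letting $n\to\infty$ in Proposition 5.2 and then using (2), we obtain, for all $x$, $u$ and $j$,
$$\sum_{y\in L_j(\pi x)}\tau^{\pi y}(x,y)\le C,\qquad \sum_{x'\in B_{(\pi u)^{(j)}}}\tau^{\pi u}(u,x')\le C. \tag{14}$$
Apply Lemma 5.1 to an open path from $x$ to $x'\in B_{\pi x}$. Together with the BK inequality, it gives
$$\tau(x,x')\le\sum_{j\ge0}2^{-j}\sum_{y\in L_j(\pi x)}\tau^{\pi y}(x,y)\sum_{i=1}^2\tau^{c_i(y)}(y,x').$$
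By (3), the last term is at most $C\tau^{\pi u}(u,x')$, where $u=\phi_i(y)$. Sum over $x'$, then over $y$, and use the two bounds in (14). □

5.3. *The two-point function.*

THEOREM (1.4). *At $p_c$, the cluster of $x$ has a finite expected number of vertices in $B_{\pi x}$, and $\sum_y\tau_{p_c}(x,y)^q<\infty$ for every $q>1$.*

PROOF. Connection probabilities are increasing and left-continuous in $p$. It is therefore enough to prove bounds that are uniform in $p<p_c$. The first assertion follows from Proposition 5.3.

Let $o\in B_b$ and $c\succeq b$. Cutting a path at its first vertex in $B_c$ and using Proposition 5.3, we get
$$\sum_{y\in B_c}\tau_b(o,y)\le Cw(o,c). \tag{15}$$
Cutting a path from $o$ to $z\in U_c$ at its last vertex in $B_c$ and using (4), we get
$$\mu_o(c)\le C\sum_{y\in B_c}\tau_b(o,y)\le Cw(o,c).$$
By (10), every child $c^+$ of $c$ now satisfies $\mu_o(c^+)\le(1-1/C)\mu_o(c)$. Hence there is an $\alpha>0$, independent of $p$, such that
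$$\mu_o(c)\le e^{-\alpha n}\qquad\text{for }c\in\Lambda_n(\pi o). \tag{16}$$

Put $M_n(o,y)=\tau_{\pi o}(o,y)\,\mathbf 1[y\in L_n(\pi o)]$. By (15) and (11), the row sums of $M_n$ are at most $C$. By (2), so are its column sums. By (15), (10) and (16), its entries are at most $Ce^{-\alpha n}$.

Every path lies in some $U_b$ and meets $B_b$. Cutting it at a vertex $o\in B_b$ shows that
$$\tau(x,y)\le\sum_{i,j\ge0}T_{ij}(x,y),\qquad\text{where }\ T_{ij}(x,y)=\sum_oM_i(o,x)M_j(o,y).$$
The row sums of $T_{ij}$ are at most $C$, and its entries are at most $Ce^{-\alpha\max(i,j)}$. For $q>1$, it follows that
$$\|\tau(x,\cdot)\|_q\le C\sum_{i,j\ge0}e^{-\alpha(1-1/q)\max(i,j)}.$$
This bound is finite and does not depend on $p$. □

PROOF OF THEOREM 1.1. Let $\mathcal G_0$ be a Cayley graph of $\Gamma$, and let $\mathcal G$ be the subdivision from Proposition 2.2. Percolation on $\mathcal G$ with parameter $p^{1/r}$ induces percolation on $\mathcal G_0$ with parameter $p$, and the critical parameters correspond. Theorem 1.4 thus gives (i), which also forces $p_c<1$.

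Write $f(g)=\tau_{p_c}(1,g)$. The sum in (1) equals $(f*f*f)(1)$. By Young's inequality it is at most $\|f\|_{3/2}^3$, which proves (ii). On a unimodular transitive graph, and so on any Cayley graph, the triangle condition implies the three estimates in (iii); see [2, 4] and, in this generality, [17]. □

**6. Examples.** The hypothesis of Theorem 1.1 passes from a group to every finitely generated group that virtually maps onto it, because the new kernel maps onto the old one. For Corollary 1.2 it therefore suffices to treat the three listed classes.

6.1. *Wreath products and ascending HNN extensions.* Let $Q_0$ have finite index in $Q$, and let $h:Q_0\to\mathbb Z$ be onto. Extend $h$ to the finite-index subgroup $(\bigoplus_QA)\rtimes Q_0$ of $A\wr Q$. Its kernel is $(\bigoplus_QA)\rtimes\ker h$. A finitely generated subgroup of this kernel changes the lamps on only finitely many $\ker h$-orbits in $Q$, and there are infinitely many orbits. So the kernel is not finitely generated.

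The group $BS(1,n)$ maps onto $\mathbb Z$ with kernel $\mathbb Z[1/n]$. Thompson's group $F$ maps onto $\mathbb Z$ by $f\mapsto\log_2f'(0)$. The kernel is the strictly increasing union of the subgroups that fix $[0,2^{-j}]$ pointwise. This proves parts (a) and (b) of Corollary 1.2.

6.2. *Metabelian groups.* We use the valuation argument of Bieri and Strebel [6]. Let $G$ be finitely generated, metabelian and not polycyclic. Put $A=G'$ and $Q=G/A$. Then $A$ is a finitely generated module over the Noetherian ring $\mathbb ZQ$, and it is not finitely generated as an abelian group.

A prime filtration of $A$ gives a prime $\mathfrak p$ in its support such that $\mathbb ZQ/\mathfrak p$ is not finitely generated as an abelian group. Let $K$ be the fraction field of this domain. The image of some $t\in Q$ in $K$ is not integral over $\mathbb Z$. Since $K$ is a finitely generated field, it has a discrete valuation $v$ with $v(t)<0$. Restricting $v$ to the image of $Q$ gives a nonzero homomorphism $h:G\to\mathbb Z$.

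Since $\mathfrak p$ is in the support of $A$, there is a nonzero $\mathbb ZQ$-linear map $f:A\to K$. Suppose that $N=\ker h$ is finitely generated. The group $N/A$ is finitely presented, so $A$ is generated by the $N$-conjugates of finitely many elements. The function $v\circ f$ is invariant under conjugation by $N$, and is therefore bounded below on $A$. But $v(f(t^n\cdot a))\to-\infty$ whenever $f(a)\ne0$. This contradiction proves part (c) of Corollary 1.2.

6.3. *Groups acting on trees and linear groups.* By [19], on a nonamenable Cayley graph the matrix $\tau_p$ is bounded on $\ell^2$ for some $p>p_c$. This implies (1). To prove Corollary 1.3, we may therefore assume that $\Gamma$ is amenable.

Let $\Gamma$ act on a tree with no fixed point and no invariant line. Since $\Gamma$ is finitely generated, it contains a hyperbolic element [21]. Since it has no nonabelian free subgroup, it fixes an end. Signed translation toward that end is a nonzero homomorphism to $\mathbb Z$, and every element of its kernel $N$ fixes a point. If $N$ were finitely generated, its fixed points would form a nonempty invariant subtree. The cyclic group $\Gamma/N$ would preserve a line in that subtree, contrary to the assumption. Hence Theorem 1.1 applies.

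Finally, let $\Gamma$ be linear, amenable and not virtually polycyclic. By the Tits alternative [23] and Mal'cev's theorem [24], it has a finite-index subgroup $G$ with $G'$ nilpotent. If $G'/G''$ were finitely generated, then $G'$ would be finitely generated and $G$ would be polycyclic. So $G/G''$ is a finitely generated metabelian group that is not polycyclic, and Corollary 1.2 applies. □
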